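\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\BC}{\mathbb C}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BA}{\mathbb A}
\newcommand{\SO}{\mathcal O}
\newcommand{\SD}{\mathcal D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Bs}{\operatorname{Bs}}
\newcommand{\hd}[1]{\par\bigskip\noindent{\bf #1}\par\nobreak\smallskip}
\newcommand{\no}[1]{\par\medskip(#1)\ }
\newcommand{\Prf}{\par{\it Proof. }}

\title[Optimal bounds for spannedness of adjoint bundles]
{Optimal bounds in the Ein--Lazarsfeld--Fujita criterion\\ of spannedness of adjoint bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

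\begin{document}
\maketitle

\hd{Introduction}

Let $B$ be a nef and big line bundle on a smooth complex projective threefold $M$ with canonical bundle $K$, and let $x$ be a point such that
\begin{equation}\tag{$*$}
BC\ge3\ \text{ for every curve }C\ni x,\qquad B^2S\ge7\ \text{ for every surface }S\ni x.
\end{equation}
Ein and Lazarsfeld \cite{EL} showed that $K+B$ is spanned at $x$ when $B^3\ge92$. Fujita \cite{F} lowered $92$ to $51$, and doubted that $51$ is optimal. We show that the optimal number is $29$.

For surfaces, Reider's criterion \cite{R} asks for $BC\ge2$ and $B^2\ge5$. For threefolds, Kawamata \cite{Ka} and Helmke \cite{He} proved that $B^3>27$ is enough if $B$ is ample and the number $7$ in $(*)$ is raised to $9$; see \cite{Li} for singular threefolds. In dimension $n$, the spannedness of $K+(n+1)L$ for ample $L$ was proved for $n=4,5$ in \cite{Ka}, \cite{YZ}. After the general bounds of \cite{AS}, \cite{He}, \cite{GL} and \cite{Ha}, it was recently proved for all $n$ in the preprint \cite{O}. These statements do not say how far a large volume can compensate for subvarieties of small degree, which is the question raised by $(*)$. Our answers are as follows.

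\medskip
{\bf Theorem 1.} {\sl Let $M$, $B$, $x$ satisfy $(*)$. If $B^3\ge29$, then $K+B$ is spanned at $x$. On the other hand, there exist $M$, $B$, $x$ satisfying $(*)$ with $B^3=28$ and $x\in\Bs|K+B|$.}
\medskip

The first half is a case of a criterion which holds in every dimension. We state it in the logarithmic setting of \cite[(4.3)]{F}, and we allow $x$ to be singular.

\medskip
{\bf Theorem 2.} {\sl Let $(M,\Delta)$ be a projective pair of dimension $n$ which is klt at a point $x$. Let $A$ be a line bundle such that $B=A-(K_M+\Delta)$ is nef. Let $a_1,\dots,a_n$ be positive numbers such that
$$B^dZ\ge a_1a_2\cdots a_d\quad\text{for every subvariety $Z\ni x$ of dimension $d$},\quad 1\le d\le n.$$

1) If $\dfrac1{a_1}+\dots+\dfrac1{a_n}<1$, then $A$ is spanned at $x$.

2) For any rational numbers $0<a_1\le\dots\le a_n$ with $\sum1/a_i\ge1$, there are such data with $M$ smooth, $x\notin\operatorname{Supp}\Delta$ and $H^0(M,A)=0$.}
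\medskip

The bound $29$ comes from $a_1=a_2=\sqrt7$. The inequality $\frac12+\frac25+\frac5{51}<1$ improves Fujita's theorem in another direction: if $B^3\ge51$, then $(*)$ may be replaced by Reider's conditions $BC\ge2$, $B^2S\ge5$. Further cases are listed in (4.3).

To prove Theorem 2 we cut down log canonical centers, and we move a general point of each center to $x$, as in \cite{AS}. Progress is measured by a weighted form of Helmke's local discrepancy \cite{He}. We never fix a divisor, however. At each step we keep all the ideals which come from bases of a space of functions on the center. Divisors made from bases originate in K-stability \cite{FO}, \cite{BJ}, where bases adapted to two filtrations are a standard tool \cite{AZ}. Optimizing over all bases, and using the properness of the flag variety to do so, were brought to the present problem in \cite{O}. That paper minimizes an exponential average and uses the Brunn--Minkowski inequality, neither of which occurs here. We use the freedom in the bases to keep the current center while the test point moves. As a result the multiplicities of the centers never enter the estimate.

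In \S1 we collect the tools. The estimate is proved in \S2. In \S3, which is independent of \S1 and \S2, we construct the example with $B^3=28$. In \S4 we finish the proofs of both theorems and say what remains open.

\hd{\S1. Basic facts}

\no{1.1} Varieties are irreducible and defined over $\BC$. A {\it pair} $(M,\Delta)$ is a normal variety with an effective $\BQ$-divisor such that $K_M+\Delta$ is $\BQ$-Cartier. A {\it valuation} means the order $v=v_E$ along a prime divisor $E$ on a resolution of $M$. Its {\it center} is the image of $E$, a closed subvariety. Its log discrepancy with respect to $(M,\Delta)$ is denoted by $\lambda(v)$.

In this section $(U,\Delta)$ is an affine klt pair, so that $\lambda(v)>0$ for every $v$. A {\it $\BQ$-ideal} is a formal product $\fd=\prod\fc_i^{e_i}$ of nonzero ideals with rational exponents $e_i\ge0$, and $v(\fd)=\sum e_iv(\fc_i)$. We say that $\fd$ is {\it lc} (resp.\ {\it klt}) {\it at} $z$ if $\lambda(v)\ge v(\fd)$ (resp.\ $\lambda(v)>v(\fd)$) for every $v$ whose center contains $z$. It is enough to test the prime divisors on one log resolution, so both conditions are open in $z$. If $\fd$ is lc at $z$, then $\fd^{1-\epsilon}$ is klt at $z$ for $0<\epsilon<1$.

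Replace each factor $\fc_i^{e_i}$ by $e_i/k$ times the sum of the divisors of $k$ general linear combinations of given generators of $\fc_i$, where $k\gg0$. This gives a $\BQ$-divisor with the same non-lc and non-klt loci as $\fd$ (cf.\ \cite[\S9.2]{La}). In this way results on divisors apply to $\BQ$-ideals.

\no{1.2} We use three standard theorems.

{\it Connectedness} (\cite[Theorem 5.48]{KM}, \cite[Theorem 1.4]{Ka}). Let $\pi:Y\to U$ be a log resolution of $(U,\Delta)$ and $\fd$. The union of the prime divisors $E\subset Y$ with $\lambda(v_E)\le v_E(\fd)$ meets each fiber of $\pi$ in a connected set.

{\it Inversion of adjunction} (\cite[Theorem 5.50]{KM}). Let $(X,\Gamma)$ be a pair and let $X_0\not\subset\operatorname{Supp}\Gamma$ be a normal Cartier divisor. If $(X_0,\Gamma|_{X_0})$ is klt, then $(X,X_0+\Gamma)$ is plt near $X_0$.

{\it Nadel vanishing} (\cite[\S9.4]{La}), in the following form. Let $(M,\Delta)$ be a projective pair, $A$ a line bundle, and $D$ an effective $\BQ$-Cartier $\BQ$-divisor with $A-(K_M+\Delta+D)$ ample. Then $A$ is spanned at every isolated point of the non-klt locus of $(M,\Delta+D)$.

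\no{1.3} {\bf Lemma.} {\sl Let $T$ be a variety, and let $\fc_1,\dots,\fc_k$ be ideal sheaves on $U\times T$ which induce nonzero ideals $\fc_{i,\tau}$ on every fiber $U\times\{\tau\}$.

1) There is a finite set $\Phi\subset\BQ^{k+1}$ with the following property. For each $\tau$ there is a log resolution of $(U,\Delta)$ and the $\fc_{i,\tau}$ on which every prime divisor $E$ has $(\lambda(v_E),v_E(\fc_{1,\tau}),\dots,v_E(\fc_{k,\tau}))\in\Phi$.

2) For fixed rational $e_i\ge0$, the set of $(z,\tau)$ such that $\prod\fc_{i,\tau}^{e_i}$ is not lc at $z$ is closed.}

\Prf This is well known. By generic smoothness, a log resolution of the total family restricts to a log resolution with the same coefficients on every fiber over a dense open subset of $T$. Noetherian induction gives 1), and shows that the set in 2) is constructible.

To see that it is closed, we may thus assume that $T$ is a smooth curve. Put $\fc=\prod\fc_i^{e_i}$, and suppose that $\fc_\tau$ is lc at $z$. By inversion of adjunction, $\fc^{1-\epsilon}$ is lc at $(z,\tau)$ on $(U\times T,\Delta\times T)$ for every small $\epsilon>0$. Hence $\fc$ is lc on a neighborhood of $(z,\tau)$. On this neighborhood its restrictions to all but finitely many fibers are lc, as required. \qed

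\no{1.4} The next lemma says that, in the presence of a non-klt center $Z$, only the restrictions of further ideals to $Z$ matter. It is a variant of a result of Ein and Lazarsfeld, see \cite[Theorem 1.10]{Ka}.

{\bf Lemma.} {\sl Let $v_0$ be a valuation with center $Z$, let $\fd$ be a $\BQ$-ideal with $v_0(\fd)\ge\lambda(v_0)$, and let $z\in Z$. Let $\fc_1,\dots,\fc_N$ be nonzero ideals and let $c\ge0$ be rational. If $\fd\prod(\fc_i+I_Z)^c$ is lc at $z$, then so is $\fd\prod\fc_i^c$.}

\Prf We change one factor at a time and absorb the others in $\fd$. So let $N=1$, $\fc=\fc_1$ and $c>0$. Take a log resolution $\pi:Y\to U$ of $\fd$, $\fc$, $I_Z$ and $\fc+I_Z$ on which $v_0$ appears. Put $\fe_s=\fd\,\fc^{c-s}I_Z^s$ for real $s\in[0,c]$, and fix a rational number $0<\epsilon<1$. For each prime divisor $E\subset Y$ meeting $\pi^{-1}(z)$, consider the affine function
$$g_E(s)=\lambda(v_E)-(1-\epsilon)v_E(\fe_s).$$
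Only finitely many different functions occur. By assumption, each is positive at $s=0$ or at $s=c$.

We claim that all the $g_E$ are positive at some common $s$. Call $E$ {\it increasing} if $v_E(\fc)>v_E(I_Z)$, and {\it decreasing} if $v_E(\fc)<v_E(I_Z)$. For the other $E$, the function $g_E$ is a positive constant. Let $J_+$ (resp.\ $J_-$) be the set of $s$ such that $g_E(s)\le0$ for some increasing (resp.\ decreasing) $E$. Each is empty or a closed interval with rational end points, and $c\notin J_+$, $0\notin J_-$. If the claim fails, they cover $[0,c]$, so they share a rational point $s$.

The ideals $\fc\SO_Y$, $I_Z\SO_Y$ and their sum are invertible, so near any point of $Y$ one of the first two contains the other. Hence an increasing divisor never meets a decreasing one. This contradicts the connectedness theorem for $\fe_s^{1-\epsilon}$, and proves the claim.

Let $\epsilon\to0$. We obtain $s\in[0,c]$ such that $\lambda(v_E)\ge v_E(\fe_s)$ for all $E$ as above. For $v_0$ this gives $s\,v_0(I_Z)\le0$. Thus $s=0$, and $\fd\fc^c$ is lc at $z$. \qed

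\no{1.5} A {\it filtration} of a finite dimensional vector space $W$ is a real function $\varphi$ on $W\setminus\{0\}$ such that every set $\{\varphi\ge s\}\cup\{0\}$ is a subspace. A basis $(g_i)$ is {\it adapted} to $\varphi$ if each of these subspaces is spanned by a part of it. An adapted basis maximizes $\sum\varphi(g_i)$ among all bases. Any two filtrations have a common adapted basis, since any two complete flags do, by the Bruhat decomposition.

\hd{\S2. The case of an ample bundle}

In this section we prove Theorem 2, 1) when $B$ is ample and the $a_i$ are rational.

\no{2.1} Fix a rational number $\theta$ with $\sum1/a_i<\theta<1$. Take $r$ such that $rB$ is very ample and has a section which vanishes on the non-klt locus of $(M,\Delta)$ but not at $x$. Let $U$ be the complement of its zero set, and put $R=\SO(U)$. The system $|rB|$ embeds $U$ as a closed subvariety of an affine space, and $(U,\Delta)$ is klt. All valuations below have centers on $U$.

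Let $Z\ni x$ be a closed subvariety of $U$ of dimension $d\ge1$, with closure $\bar Z$ in $M$. Let $W_m\subset R/I_Z$ be the image of the polynomials of degree $\le m$. For $0\ne g\in R/I_Z$, let $\deg g$ be the least $m$ with $g\in W_m$. We have
$$N_m:=\dim W_m=(B^d\bar Z)\frac{(rm)^d}{d!}+O(m^{d-1}).$$
We attach two numbers to $W_m$.

First, let $I_Z$ be generated by polynomials of degree $\le k_0$. For a basis $(g_i)$ of $W_m$ adapted to the filtration $-\deg$, put $\delta_m=\sum(\deg g_i+k_0)$. Then
$$\delta_m=(m+k_0)N_m-\sum_{k<m}N_k=(1+o(1))\frac d{d+1}\,mN_m.$$

Second, give $d$ variables the weights $1/a_1,\dots,1/a_d$, and let $\mu_m$ be the least total weight of $N_m$ distinct monomials in them. As $\rho\to\infty$, there are $(1+o(1))a_1\cdots a_d\,\rho^d/d!$ monomials of weight $\le\rho$, and their mean weight is $(1+o(1))\frac d{d+1}\rho$. Since $B^d\bar Z\ge a_1\cdots a_d$, we get
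$$\mu_m\ge(1-o(1))\frac d{d+1}\,rmN_m.$$

Therefore we can fix $m\ge1$, depending on $Z$, so that $W(Z)=W_m$, $\delta(Z)=\delta_m$ and $\mu(Z)=\mu_m$ satisfy
\begin{equation}\tag{1}
\theta\,r\,\delta(Z)\le\mu(Z).
\end{equation}

\no{2.2} For a subset $V\subset W(Z)$, let $[V]\subset R$ be the inverse image of the ideal of $R/I_Z$ generated by $V$. A {\it basis ideal} of $Z$ is a product $\fb=\prod[g_i]$, where $(g_i)$ is a basis of $W(Z)$. Its zero set is a proper closed subset of $Z$.

For any valuation $v$, the function $g\mapsto v([g])$ is a filtration of $W(Z)$, because $[g+g']\subset[g]+[g']$. So (1.5) gives:

{\sl For any two valuations $v$, $v'$, there is a basis ideal $\fb$ of $Z$ which maximizes $v(\fb)$ and $v'(\fb)$ at the same time.}

\no{2.3} We now construct subvarieties $U=Z_0\supsetneq Z_1\supsetneq\dots\supsetneq Z_k=\{x\}$ and rational numbers $c_0,\dots,c_{k-1}\ge0$. Write
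$$\SD_j=\{\fb_0^{c_0}\cdots\fb_{j-1}^{c_{j-1}}\mid \fb_i\text{ is a basis ideal of }Z_i\},$$
so that $\SD_0$ consists of the unit ideal. We require:

(a) every member of $\SD_j$ is lc at $x$;

(b) for $j\ge1$, there is a valuation $v_j$ with center $Z_j$ such that $v_j(\fd)=\lambda(v_j)$ for some $\fd\in\SD_j$.

Suppose that $Z_j\ne\{x\}$ and $\SD_j$ have been constructed. Put
$$c_j=\inf\frac{\lambda(v)-v(\fd)}{v(\fb)},$$
where $\fd\in\SD_j$, $\fb$ is a basis ideal of $Z_j$, and $v$ is a valuation with $v(\fb)>0$ whose center contains $x$. Such triples exist, since some nonzero element of $W(Z_j)$ vanishes at $x$. By (a) we have $c_j\ge0$, and for fixed $\fd$ and $\fb$ the infimum is computed on any log resolution. The tuples of bases are parametrized by a variety. So, by (1.3;1), $c_j$ is rational and is attained by some triple $(\fd,\fb,v_{j+1})$.

Let $Z_{j+1}$ be the center of $v_{j+1}$. It contains $x$ and lies in the zero set of $\fb$, hence $Z_{j+1}\subsetneq Z_j$. Conditions (a) and (b) hold for $j+1$ by the choice of $c_j$. The process reaches $\{x\}$ after at most $n$ steps.

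\no{2.4} To bound the $c_j$ we introduce test ideals. Put $d_j=\dim Z_j$. Take general linear functions $t_1,\dots,t_n$ on the ambient affine space, so that $(t_1,\dots,t_{d_j}):Z_j\to\BA^{d_j}$ is generically \'etale for every $j<k$. Take a positive integer $e$ such that all the $ea_i$ are integers. For $z\in U$ define the $\BQ$-ideal
$$\fa_z=\bigl((t_1-t_1(z))^{ea_1},\dots,(t_n-t_n(z))^{ea_n}\bigr)^{1/e}.$$
Thus $v(\fa_z)=\min_i a_i\,v(t_i-t_i(z))$. For rational $s\ge0$, put
$$X_j(s)=\{z\in U\mid \fd\,\fa_z^s\text{ is not lc at $z$ for some }\fd\in\SD_j\}.$$

{\bf Lemma.} {\sl $X_j(s)$ is closed in $U$.}

\Prf To a complete flag $V_1\subset\dots\subset V_N=W(Z_i)$ attach the {\it flag ideal} $\prod_l[V_l]$. It contains the basis ideal of any basis with $g_l\in V_l$. Conversely, given a basis and a valuation $v$, order the basis so that $v([g_1])\ge v([g_2])\ge\cdots$, and let $V_l$ be the span of $g_1,\dots,g_l$. Then $v([V_l])=v([g_l])$, so $v$ has the same value on the flag ideal as on the basis ideal.

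Hence $X_j(s)$ is unchanged if we use flag ideals in the definition of $\SD_j$. Let $\mathcal F$ be the product of the flag varieties of $W(Z_0),\dots,W(Z_{j-1})$. Apply (1.3;2) with $T=U\times\mathcal F$, and restrict to the diagonal of $U\times U$. We see that $X_j(s)$ is the image of a closed subset of $U\times\mathcal F$. Since $\mathcal F$ is projective, this image is closed. \qed

\no{2.5} {\bf Proposition.} {\sl Put $\theta_j=\theta-\sum_{i<j}c_i\,\mu(Z_i)$. Then $\theta_j>0$ and $Z_j\subset X_j(\theta_j)$ for $0\le j\le k$.}

\Prf A general point $z\in U$ is smooth, lies off $\Delta$, and has the $t_i-t_i(z)$ as local coordinates. The monomial valuation $v$ with weights proportional to the $1/a_i$ has $\lambda(v)/v(\fa_z)=\sum1/a_i<\theta$. Hence $z\in X_0(\theta)$, and the case $j=0$ follows from (2.4).

Assume the assertion for some $j<k$. Write $Z=Z_j$, $d=d_j$ and $\theta'=\max(\theta_{j+1},0)$. Let $z$ be a general point of $Z$, so that the functions $u_i=t_i-t_i(z)$, $1\le i\le d$, are local coordinates on $Z$ at $z$. By the induction hypothesis there are $\fd\in\SD_j$ and a valuation $v$, with center containing $z$, such that
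\begin{equation}\tag{2}
v(\fd)+\theta_j\,v(\fa_z)>\lambda(v).
\end{equation}
If $j\ge1$, we use (2.2) to replace each factor of $\fd$ by a basis ideal which maximizes both $v$ and $v_j$. Then (2) still holds, and by (2.3;b) we also have
\begin{equation}\tag{3}
v_j(\fd)\ge\lambda(v_j).
\end{equation}

Give $u_i$ the weight $1/a_i$, and order the monomials in $u_1,\dots,u_d$ first by weight and then lexicographically. By Gaussian elimination, $W(Z)$ has a basis $g_1,\dots,g_N$ whose Taylor series at $z$ have distinct lowest monomials. The weights $w_1,\dots,w_N$ of these monomials satisfy $\sum w_l\ge\mu(Z)$. Let $\fc_l\subset R$ be the ideal generated by the monomials in $u_1,\dots,u_d$ of weight $\ge w_l$. Then
$$[g_l]\subset\fc_l+I_Z\ \text{ near }z,\qquad v(\fc_l)\ge w_l\,v(\fa_z).$$
The second relation holds because $v(u_i)\ge v(\fa_z)/a_i$.

Since $\theta'+c_j\sum w_l\ge\theta_j$, it follows from (2) that $\fd\,\fa_z^{\theta'}\prod\fc_l^{c_j}$ is not lc at $z$. Hence $\fd\,\fa_z^{\theta'}\prod(\fc_l+I_Z)^{c_j}$ is not lc at $z$. For $j\ge1$ this follows from (3) and (1.4), while for $j=0$ we have $I_Z=0$. A fortiori $\fd\,\fa_z^{\theta'}\prod[g_l]^{c_j}$ is not lc at $z$. This means that $z\in X_{j+1}(\theta')$.

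By (2.4) we conclude that $Z\subset X_{j+1}(\theta')$. In particular $x\in X_{j+1}(\theta')$. But $x\notin X_{j+1}(0)$ by (2.3;a). So $\theta'>0$, that is, $\theta_{j+1}=\theta'>0$. As $Z_{j+1}\subset Z$, the induction is complete. \qed

\no{2.6} Now let $v=v_k$, whose center is $x$. For each $j<k$ take a basis of $W(Z_j)$ adapted both to $g\mapsto v([g])$ and to $-\deg$. Its basis ideal $\fb_j$ is generated by polynomials of degree $\le\delta(Z_j)$, that is, by sections of $r\delta(Z_j)B$. By (2.3), the $\BQ$-ideal $\fd=\prod\fb_j^{c_j}$ is lc near $x$, and $v(\fd)=\lambda(v)$. By (1) and $\theta_k>0$,
$$\gamma:=\sum_jc_j\,r\,\delta(Z_j)\le\theta^{-1}\sum_jc_j\,\mu(Z_j)<1.$$

For small rational $\epsilon>0$, the $\BQ$-ideal $\fd^{1-\epsilon}\fm_x^{\epsilon\lambda(v)}$ is klt on a punctured neighborhood of $x$, and is not klt at $x$. The ideal $\fm_x$ is generated by sections of $rB$. Passing to general sections as in (1.1), we obtain an effective $\BQ$-divisor
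$$D\sim_\BQ\bigl((1-\epsilon)\gamma+\epsilon r\lambda(v)\bigr)B$$
on $M$ such that $x$ is an isolated point of the non-klt locus of $(M,\Delta+D)$. For small $\epsilon$, $B-D$ is ample. Hence $A$ is spanned at $x$ by (1.2).

\hd{\S3. The case of degree 28}

Our threefold will be a modification of a $\BP^1$-bundle over the following surface.

\no{3.1} {\bf Proposition.} {\sl There are a smooth projective surface $S$, a point $x\in S$ and integral divisors $L$, $P$ on $S$ such that

1) $L$ is nef, $L^2=7$, and $L\Gamma\ge3$ for every curve $\Gamma\ni x$;

2) $|4P-3L|$ has a member which does not pass through $x$;

3) $x\in\Bs|K_S+P|$.}

The surface will be birational to a quotient by the symmetric group of order $6$, and 3) will come from the residue theorem. We shall have $L=\frac83D-\frac19F$, where $D^2=1$, $DF=0$ and $F^2=-9$. Most of the construction serves to make this divisor integral.

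\no{3.2} Blow up eight general points of $\BP^2$. Consider the class of curves of degree $10$ with multiplicity $6$ at one of the points and $3$ at the other seven. Quadratic transformations, each centered at three points of highest multiplicity, reduce it as follows:
$$(10;6,3^7)\to(8;4,3^5,1^2)\to(6;3^3,2,1^4)\to(3;2,1^4)\to(2;1^3)\to(1).$$
So this class is the pull-back of a line under another birational morphism to $\BP^2$. Two general members meet transversally at one point, which lies off the eight exceptional curves.

Thus we have forms $Q_1,Q_2$ of degree $10$ in $s_0,s_1,s_2$ with exactly nine common zeros. At one zero they are local coordinates. At each of the other eight, a single blow-up turns $(Q_1,Q_2)$ into the ideal of $3$ or $6$ times the exceptional curve. We choose the coordinates so that $s_0\ne0$ at all nine points.

\no{3.3} Take variables $z_1,z_2,t_1,t_2,s_1,s_2$ of degrees $1,1,3,3,8,8$. Let $\zeta$ be a primitive cube root of unity. Let $G\cong\mathfrak S_3$ be the group generated by
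$$\sigma:(z_1,z_2,t_1,t_2)\mapsto(\zeta z_1,\zeta^2z_2,\zeta t_1,\zeta^2t_2),\qquad
\iota:(z_1,z_2,t_1,t_2)\mapsto(z_2,z_1,t_2,t_1),$$
acting trivially on $s_1,s_2$. The following forms, of degrees $8,4,8,9,6$, are invariant:
\begin{gather*}
s_0=(z_1z_2)^4,\qquad u=z_2t_1+z_1t_2,\qquad u'=z_1^5t_1+z_2^5t_2,\qquad w=t_1^3+t_2^3,\\
f=t_1t_2+z_1z_2u-z_1^6-z_2^6.
\end{gather*}

Let $\tilde p\in\BC^6$ be the point where $t_1=1$ and the other variables vanish. Near $\tilde p$, the slice $\{t_1=1,\ f=0\}$ has the coordinates $z_1,z_2,s_1,s_2$, because there
\begin{equation}\tag{4}
t_2=\frac{z_1^6-z_1z_2^2+z_2^6}{1+z_1^2z_2}.
\end{equation}
The stabilizer of $\tilde p$ in $\BC^*\times G$ consists of the $(\alpha,\sigma^k)$ with $\alpha^3\zeta^k=1$. It is cyclic of order $9$. With $\eta=\alpha^{-1}$, it multiplies $z_1,z_2,s_1,s_2$ by $\eta^2,\eta^5,\eta,\eta$. We give these four coordinates the {\it weights} $2,5,1,1$, to be distinguished from their degrees. The expansion at $\tilde p$ of an invariant form of degree $e$ involves only weights $\equiv-e\pmod9$. For $e=80$ these are $1,10,19,\dots$.

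Let $V_2$ be the space of invariant forms of degree $80$ in the ideal $(t_1,t_2)$. Let $V_1\subset V_2$ consist of the forms whose expansion has no term of weight $1$. Writing $\chi=u(z_1z_2)^{34}$, we have
\begin{equation}\tag{5}
s_1w^8,\ s_2w^8\in V_2,\qquad
u^2w^8,\ u'w^8,\ u's_0^9,\ \chi s_0,\ \chi s_1,\ \chi s_2,\ \chi u^2\in V_1.
\end{equation}
For $i=1,2$, let $H_i$ be the sum of $Q_i(s_0,s_1,s_2)$ and a general element of $V_i$. Put
$$\Sigma=\{f=H_1=H_2=0\}\subset\BP(1,1,3,3,8,8).$$
The forms $Q_i(0,s_1,s_2)$ have no common zero, so $z_1,z_2,t_1,t_2$ have no common zero on $\Sigma$. Hence $\Sigma$ is finite over the surface $\{f=0\}\subset\BP(1,1,3,3)$, and has pure dimension two.

An invariant form $g$, not identically zero on $\Sigma$, defines an effective $\BQ$-Cartier divisor on $\Sigma/G$, since a power of $g$ is a section of a line bundle there. We denote by $(g)$ its pull-back to a resolution. Let $p\in\Sigma/G$ be the image of $\tilde p$.

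\no{3.4} {\bf Lemma.} {\sl 1) The set $\Sigma\cap\{t_1=t_2=0\}$ consists of nine free $G$-orbits of smooth points. At the points of one orbit, $t_1$ and $t_2$ give local coordinates. At each of the other points, a single blow-up turns $(t_1,t_2)$ into the ideal of $3$ or $6$ times the exceptional curve.

2) The curve $\Sigma\cap\{t_2=0\}$ and the surface $\Sigma$ are irreducible.

3) The only common zero of $s_0,s_1,s_2,u^2$ on $\Sigma/G$ is $p$.

4) The point $p$ is normal. Its minimal resolution has a single exceptional curve $F$, and $F^2=-9$. The coefficients of $F$ in $(s_1)$ and $(t_1t_2)$ are $\frac19$ and $\frac43$.}

\Prf 1) Where $t_1=t_2=0$, the equation $f=0$ says that $(z_1/z_2)^6=-1$, and $G$ permutes these six values simply transitively. Near such points put $z_2=1$, and use the coordinates $z_1,t_1,t_2$ and the invariant functions $y_i=s_i/s_0$. We have
$$H_i/s_0^{10}=Q_i(1,y_1,y_2)+b_{i1}t_1+b_{i2}t_2$$
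with regular functions $b_{ij}$. So there is one orbit for each of the nine points of (3.2).

As linear forms in $t_1,t_2$, the forms $u,u'$ have determinant $z_2^6-z_1^6=2$ at these points. Since $\chi s_0$ and $u's_0^9$ lie in $V_1$, we get $\det(b_{ij})\ne0$ there for general $H_i$. Thus the Jacobian of the three equations with respect to $z_1,t_1,t_2$ is invertible. Hence $\Sigma$ is smooth at these points, the map $(y_1,y_2)$ is \'etale, and $(t_1,t_2)=(Q_1,Q_2)$ as ideals. Now 1) follows from (3.2).

2) In $\BP(1,1,3,3)$, the equations $f=t_2=0$ define the irreducible curve
$$C_0:\ z_1z_2^2t_1=z_1^6+z_2^6.$$
Let $C_0^\circ$ be its open subset $z_1z_2t_1\ne0$. The inverse image $\Omega$ of $C_0^\circ$ in $\BP(1,1,3,3,8,8)$ is $C_0^\circ\times\BA^2$, with fiber coordinates $y_1,y_2$. The form $\chi s_0$ does not vanish on $\Omega$, and $u^2/s_0=(z_1^6+z_2^6)^2/(z_1z_2)^6$ is not constant on $C_0^\circ$. So the last four forms in (5) define a quasi-finite morphism on $\Omega$. Applying Bertini's irreducibility theorem twice, we see that $\Sigma\cap\Omega$ is irreducible.

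Every component of $\Sigma\cap\{t_2=0\}$ has positive dimension and is finite over $C_0$, so it meets $\Omega$. Thus this curve is irreducible. Every component of $\Sigma$ meets $\{t_2=0\}$ in a curve, hence contains the smooth points found in 1). So $\Sigma$ has only one component.

3) At a common zero we may assume $z_2=0$, by symmetry. Then $z_1t_2=0$ and $t_1t_2=z_1^6$, which forces $z_1=0$ and $t_1t_2=0$. This is the orbit of $\tilde p$.

4) The germ of $\Sigma/G$ at $p$ is the quotient of the germ $\{H_1=H_2=0\}$ in the above slice by the cyclic group of order $9$. By (5), the part of $H_2$ of weight $1$ is a general linear form in $s_1,s_2$. So $H_2=0$ can be solved as $s_2=\kappa s_1+(\text{terms of weight}\ge10)$, with $\kappa$ general. The remaining equation becomes
$$h(s_1,z_1,z_2)+(\text{terms of weight}>10)=0,$$
where $h$ is homogeneous of weight $10$. The coefficient of $s_1^{10}$ in $h$ is $Q_1(0,1,\kappa)\ne0$. The expansions of $u^2w^8$ and $u'w^8$ begin with $z_2^2$ and $z_1^5$, so the coefficients of these two monomials in $h$ can be varied freely. By Bertini's theorem, $h=0$ is a smooth irreducible curve $\tilde F$ in the smooth locus of $\BP(1,2,5)$.

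Therefore the germ is an isolated hypersurface singularity, hence normal. The blow-up with weights $(1,2,5)$ resolves it, with exceptional curve $\tilde F$ and $\tilde F^2=-10/(1\cdot2\cdot5)=-1$. The cyclic group acts with these same weights. So it fixes $\tilde F$ pointwise and acts faithfully on its normal bundle. The quotient of the resolution is thus smooth, and the image $F$ of $\tilde F$ pulls back to $9\tilde F$. Hence $F^2=-9$. Finally $s_1$ has order $1$ along $\tilde F$, and $t_2$ has order $12$ by (4). \qed

\no{3.5} Let $x\in\Sigma/G$ be the image of the first orbit in (3.4;1). Take a resolution $S\to\Sigma/G$ which is an isomorphism near $x$, is the ordinary blow-up near the images of the other eight orbits, and is minimal over $p$. Let $E$ be the sum of the eight $(-1)$-curves, taken with the multiplicities $3$ or $6$ of (3.4;1). Put
$$D=\tfrac38(s_1)-E,\qquad L=(s_1)-\tfrac83E-\tfrac19F=\tfrac83D-\tfrac19F.$$
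Away from $F$, the divisor $(s_1)$ is locally the divisor of a rational function $s_1/g$, where $g$ is one of the four forms of degree $8$ in (3.4;3). The coefficients of $E$ are divisible by $3$. Together with (3.4;4), this shows that $L$ is integral.

Let $q:\Sigma'\to S$ be the minimal resolution of the normalization of $S$ in the function field of $\Sigma$. Then $q$ has degree $6$, and $\Sigma'$ maps to $\Sigma$. The pull-back of $\SO(3)$ to $\Sigma'$ is a line bundle, generated by $z_1^3,z_2^3,t_1,t_2$. By (3.4;1), the divisors
$$D_i=\dv(t_i)-q^*E\qquad(i=1,2)$$
are effective and linearly equivalent. They meet only at the six points $x_1,\dots,x_6$ over $x$, and there transversally. We have $D_i\equiv q^*D$. Intersecting with a general member of the pencil spanned by $D_1$ and $D_2$, we obtain
\begin{equation}\tag{6}
D^2=1,\qquad D\Gamma\ge\mult_x\Gamma\quad\text{for every curve }\Gamma\subset S.
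\end{equation}
Also $DF=0$, since $F$ is contracted in $\Sigma/G$ and is disjoint from $E$. Hence $L^2=\frac{64}9-\frac19=7$.

Consider the effective $\BQ$-divisor
$$C^+=(t_1t_2)-2E-\tfrac43F\equiv2D-\tfrac43F.$$
It does not contain $F$, and $C^+F=12$. By (3.4;2), exactly one of its components, say $C$, is not contracted in $\Sigma/G$. This curve has coefficient $1$ and has a node at $x$. So $DC\ge2$ and $CF\le12$, which gives
$$LC\ge\tfrac{16}3-\tfrac{12}9=4.$$
Any other component $\Gamma$ of $C^+$ avoids both $x$ and $F$, and $L\Gamma=\frac83D\Gamma\ge0$. For a curve $\Gamma$ not contained in $C^+$, we use
$$L\equiv\tfrac52D+\tfrac1{12}C^+.$$
By (6) this gives $L\Gamma\ge\frac52\mult_x\Gamma$. As $L\Gamma$ is an integer, (3.1;1) is proved.

\no{3.6} Put $m=z_1^6-z_2^6$. This form is fixed by $\sigma$, changes sign under $\iota$, and does not vanish at the $x_i$. The support of the $\BQ$-divisor $\Theta=\frac12(m^2)-2E$ does not contain $x$. We may blow up $S$ away from $x$ and pull back all our divisors, without affecting (3.1;1) or the properties of $D_1,D_2$. So we assume that $\Theta$ has simple normal crossing support, and we put $P=\lceil\Theta\rceil$.

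We have $4\Theta-3(L+\frac19F)=\dv(m^4/s_1^3)$, which is principal on $S$. Therefore
$$4P-3L\sim4(P-\Theta)+\tfrac13F.$$
The right side is an effective integral divisor which avoids $x$. This proves (3.1;2).

Let $\omega$ be a nonzero rational $2$-form on $S$ with $\dv(\omega)+P\ge0$. It is regular at $x$, and we must show that it vanishes there. The pair $(S,P-\Theta)$ is klt, so all the coefficients of $K_{\Sigma'/S}-q^*(P-\Theta)$ are $>-1$ (\cite[Proposition 5.20]{KM}). The divisor $\dv(q^*\omega)+q^*\Theta$ is at least as large as this one. It is also integral, because $q^*\Theta=\dv(m)-2q^*E$. Hence it is effective. It follows that the poles of
$$\omega'=\frac m{t_1t_2}\,q^*\omega$$
are bounded by $D_1+D_2$. By the global residue theorem (\cite[Chapter 5, \S1]{GH}), the residues of $\omega'$ with respect to the ordered pair $(D_1,D_2)$, taken at the points $x_1,\dots,x_6$ of $D_1\cap D_2$, have sum zero.

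Near these points, $\sigma$ preserves $\omega'$, $D_1$ and $D_2$. The involution $\iota$ changes the sign of $\omega'$. It also interchanges $D_1$ and $D_2$, which changes the sign of the residue once more. So the six residues are equal, and each is zero. Since $D_1$ and $D_2$ are transversal and $m(x_i)\ne0$, the form $\omega$ vanishes at $x$. This proves (3.1;3), and completes the proof of (3.1). \qed

\no{3.7} We now construct the threefold. Take $T\in|4P-3L|$ with $x\notin T$, and put $N=L-P$, so that $4N+T\sim L$. Let $\rho:Y\to S$ be the $\BP^1$-bundle with disjoint sections $S_0$, $S_\infty$ such that $S_0-S_\infty\sim\rho^*N$. Then
$$4S_0+\rho^*T\sim4S_\infty+\rho^*L.$$
Take a birational morphism $\pi:M\to Y$ from a smooth projective threefold, isomorphic over $Y\setminus S_\infty$, which turns the ideal $\SO(-4S_\infty)+\SO(-\rho^*T)$ into an invertible ideal $\SO(-\Xi)$. The divisors
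$$B=\pi^*(4S_0+\rho^*T)-\Xi,\qquad B_\infty=\pi^*(4S_\infty)-\Xi$$
are effective and disjoint. Moreover $B\sim B_\infty+L_M$, where $L_M$ is the pull-back of $L$.

A curve contained in $B_\infty$ has $B$-degree $0$. Any other curve has nonnegative degree on both $B_\infty$ and $L_M$. So $B$ is nef. The bundles $B$ and $L_M$ agree on the support of $B$, and $S_0$ is the only component of $B$ which dominates $S$. Hence
$$B^3=L_M^2B=4L^2=28.$$

Identify $S$ with $S_0\subset M$. Then $B|_S\sim L$ and $(K_M+B)|_S\sim K_S-N+L=K_S+P$. By (3.1;3), $x\in\Bs|K_M+B|$.

It remains to check $(*)$. For $S$ itself and for curves in $S$, it is (3.1;1). Near $x$ the divisor $B$ equals $4S$. So a curve through $x$ which is not contained in $S$ has degree $\ge4$. A surface $S'\ne S$ through $x$ meets $S$ along some curve $\Gamma\ni x$, and $B^2S'\ge4L\Gamma\ge12$. Thus $(M,B,x)$ is the example announced in Theorem 1.

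\hd{\S4. Concluding remarks}

\no{4.1} {\it Proof of Theorem 2, 1).} Decreasing the $a_i$ slightly, we may assume that they are rational. The $\BQ$-bundle $B$ is nef and $B^n>0$, so $B\sim_\BQ H+E$ with $H$ ample and $E$ effective. For small rational $\epsilon>0$, the pair $(M,\Delta+\epsilon E)$ is klt at $x$, and
$$B'=A-(K_M+\Delta+\epsilon E)\sim_\BQ(1-\epsilon)B+\epsilon H$$
is ample. We have $B'^dZ\ge(1-\epsilon)^dB^dZ$ for every $Z$ of dimension $d$. For small $\epsilon$, the reciprocals of the numbers $(1-\epsilon)a_i$ still have sum $<1$. So \S2 applies. \qed

\no{4.2} {\it Proof of Theorem 2, 2).} Multiplying the $a_i$ by a common factor $\ge1$, we may assume that $\sum1/a_i=1$. Write $1/a_i=q_i/q$, where the $q_i$ are positive integers with greatest common divisor $1$ and $q=\sum q_i$. Let $Y=\BP(1,q_1,\dots,q_n)$, with coordinates $y_0,\dots,y_n$. Put $H=\{y_0=0\}$, and let $x$ be the origin of $Y\setminus H=\BA^n$. Take a log resolution $\pi:M\to Y$ of $(Y,H)$ which is an isomorphism over $\BA^n$. Put
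$$B=q\,\pi^*H,\qquad\Delta=\lceil B\rceil-B,\qquad A=K_M+\lceil B\rceil.$$
Then $H^0(M,A)\subset H^0(Y,K_Y+qH)=H^0(Y,-H)=0$.

Let $Z\ni x$ be a subvariety of $Y$ of dimension $d\ge1$. The set $\{y_d=\dots=y_n=0\}$ has dimension $d-1$, so $Z\not\subset\{y_i=0\}$ for some $i\ge d$. This divisor is Cartier at $x$ and is $\BQ$-linearly equivalent to $qH/a_i$. If $Z'$ is a component through $x$ of its intersection with $Z$, then
$$(qH)^dZ\ge a_i\,(qH)^{d-1}Z'\ge a_d\,(qH)^{d-1}Z'.$$
By induction, $(qH)^dZ\ge a_1\cdots a_d$. \qed

Here $B^n=a_1\cdots a_n$. If the $a_i$ are integers with $\sum1/a_i=1$, then $qH$ is Cartier, so $B$ is a line bundle and $\Delta=0$.

\no{4.3} Theorem 1 is the sixth row of the following table.

{\bf Corollary.} {\sl Let $B$ be a nef line bundle on a smooth projective threefold, and let $x$ be a point. Suppose that $BC\ge e_1$ for every curve $C\ni x$, that $B^2S\ge e_2$ for every surface $S\ni x$, and that $B^3\ge e_3$, where $(e_1,e_2,e_3)$ is one of the triples below. Then $K+B$ is spanned at $x$. In the rows marked $\dagger$, the number $e_3$ cannot be lowered.}
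$$\renewcommand{\arraystretch}{1.25}
\begin{array}{l|l|l}
(e_1,e_2,e_3)&(a_1,a_2,a_3)&a_1a_2a_3\\ \hline
(2,5,51)&(2,\ \frac52,\ 10)&50\\
(2,6,37)^\dagger&(2,\ 3,\ 6)&36\\
(2,7,33)^\dagger&(2,\ \frac72,\ \frac{14}3)&32.66\cdots\\
(3,5,48)&(\sqrt5,\ \sqrt5,\ 5+2\sqrt5)&47.36\cdots\\
(3,6,33)&(\sqrt6,\ \sqrt6,\ 3+\sqrt6)&32.69\cdots\\
(3,7,29)^\dagger&(\sqrt7,\ \sqrt7,\ \frac13(7+2\sqrt7))&28.68\cdots\\
(3,8,28)^\dagger&(\sqrt8,\ \sqrt8,\ 2+\sqrt2)&27.31\cdots
\end{array}$$

\Prf In each row we have $\sum1/a_i=1$, $a_1\le e_1$, $a_1a_2=e_2$ and $a_1a_2a_3<e_3$. Increase $a_3$ slightly and apply Theorem 2, 1). The sixth row is sharp by (3.7). The second, third and seventh rows are sharp by the examples of (4.2) for $(a_i)=(2,3,6)$, $(2,4,4)$ and $(3,3,3)$, which have $B^3=36$, $32$ and $27$. \qed

\no{4.4} In the situation of Theorem 2, let $m_d>0$ be the least value of $B^dZ$ over the $d$-dimensional subvarieties through $x$, and put $m_0=1$. Taking $a_d=m_d/m_{d-1}$, we find that at a base point of $|A|$
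$$\frac1{m_1}+\frac{m_1}{m_2}+\dots+\frac{m_{n-1}}{m_n}\ge1.$$
A sum of the same shape, formed with mixed multiplicities, is the lower bound of Demailly and Pham \cite{DP} for log canonical thresholds. For $n=2$ the inequality recovers Reider's criterion. The uniform hypotheses $m_d\ge n^d$, $m_n>n^n$ of \cite[Conjecture 2]{Ka} correspond to the special choice $a_1=\dots=a_{n-1}=n<a_n$ in Theorem 2.

\no{4.5} The table cannot be extended to $e_2=4$. Let $(S,L)$ be an abelian surface with a polarization of type $(1,2)$ which generates its N\'eron--Severi group. Then $L^2=4$, and the pencil $|L|$ has base points. On $S\times\BP^1$ take $B=L\boxtimes\SO(k)$ with $k\ge4$. All curves and surfaces have degree $\ge4$, and $B^3=12k$ is arbitrarily large, but $K+B$ is not spanned.

Two questions remain. We do not know whether $e_3$ is optimal for line bundles in the three unmarked rows of (4.3). Also, the bundle in (3.7) is nef and big but not ample, and we do not know whether $B^3=28$ is enough in Theorem 1 when $B$ is ample.

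\end{document}
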